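\documentclass[leqno]{article}
\usepackage[hmargin=30mm,vmargin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\rel}{rel}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
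\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{cor}[Thm]{Corollary}

\begin{document}
\title{The $3$-adic distribution of $L$-series values\\ of sextic twists over $\QQ[\sqrt{-3}]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The normalized central value $S_{D\alpha}$ of the elliptic curve $y^2=x^3+16D^2\alpha^3$ over $\QQ[\sqrt{-3}]$ is an integer square, by work of Rosu and of Burungale and Flach. We prove a converse modulo every power of $3$. For fixed $\alpha$ of non-square norm, we compute the density of the integers $D$ for which $S_{D\alpha}$ lies in a given class modulo $3^k$. Every square class has positive density, and $S_{D\alpha}\neq0$ for almost all $D$. For every non-square $\alpha$, we show that the prime-to-$3$ parts of the nonzero values $S_{D\alpha}$ are equidistributed among the squares in $\ZZ_3^\times$.
\end{abstract}

\section{Introduction}

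Let $K=\QQ[\sqrt{-3}]$ and $\omega=\frac{-1+\sqrt{-3}}2$. We study the elliptic curves over $K$
\[
E_{D,\alpha}:\ y^2=x^3+16D^2\alpha^3,\qquad D\in\ZZ_{>0},\quad 0\ne\alpha\in\OO_K,
\]
and their normalized central values
\[
S_{D\alpha}=\frac{(\#E_{D,\alpha}(K)_{tor})^2}{c_{E_{D,\alpha}}\Omega_{D\alpha}\overline\Omega_{D\alpha}}\,L(E_{D,\alpha}/K,1).
\]
Here $c_{E_{D,\alpha}}$ is the product of the Tamagawa numbers, and $\Omega_{D\alpha}$ generates the period lattice of a N\'eron differential.

For $\alpha$ prime and $(D,6\alpha)=(\alpha,6)=1$, Rosu \cite{Ro} expressed this value through the square of a trace of a theta quotient at a CM point, extending work of Rodriguez-Villegas and Zagier \cite{RVZ}. She deduced that it is an integer square up to a factor $2^{2a}3^{2b}$. Both the factor and the hypotheses have since been removed. Burungale and Flach \cite[Corollary 1]{BF} prove that if $L(E_{D,\alpha}/K,1)\ne0$, then $E_{D,\alpha}(K)$ and $\Sha(E_{D,\alpha}/K)$ are finite and
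\begin{equation}\label{BSD}
S_{D\alpha}=\#\Sha(E_{D,\alpha}/K).
\end{equation}
By Cassels \cite{C}, $S_{D\alpha}$ is therefore always an integer square.

These theorems do not say which squares occur, or how often $S_{D\alpha}$ is nonzero. We determine the distribution of $S_{D\alpha}$ in $\ZZ_3$. Put
\[
\delta_b=3^{-b}\prod_{i=1}^{b}(1-9^{-i})^{-1}\prod_{i\ge1}(1-3^{1-2i}),\qquad b\ge0.
\]
Then $\delta_0\approx0.639$, $\delta_1\approx0.240$ and $\sum_b\delta_b=1$.

\begin{Thm}\label{thm1}
Let $\alpha\in\OO_K$ be such that $\Nm\alpha$ is not a square. For all integers $b\ge0$, $k\ge1$ and $u\equiv1\ (3)$, we have
\[
\lim_{X\to\infty}\frac1X\,\#\{D\le X:\ S_{D\alpha}\equiv3^{2b}u \bmod 3^{2b+k}\}=\frac{\delta_b}{3^{k-1}}.
\]
The same proportions hold among the cube-free $D$ prime to $6\alpha$.
\end{Thm}

For example, each of the classes $1,4,7$ modulo $9$ is taken with density $\delta_0/3\approx0.213$. In particular, being a square is the only $3$-adic constraint on these values:

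\begin{cor}
Suppose that $\Nm\alpha$ is not a square.
\begin{enumerate}[(i)]
\item A class modulo $3^k$ contains some $S_{D\alpha}$ if and only if it is a square. It is then attained for a set of $D$ of positive density.
\item For a set of $D$ of density $1$, $S_{D\alpha}$ is a positive integer square, $E_{D,\alpha}(K)$ is finite, and \eqref{BSD} holds.
\end{enumerate}
\end{cor}

When $\Nm\alpha$ is a square, the curves descend to $\QQ$ and root numbers force many of the values to vanish. The next result includes this case, and so covers every $\alpha$ considered in \cite{Ro}.

\begin{Thm}\label{thm2}
Let $\alpha\in\OO_K$ be any non-square, and let $k\ge1$ and $u\equiv1\ (3)$. Among the $D\le X$ with $S_{D\alpha}\ne0$, the proportion with
\[
3^{-v_3(S_{D\alpha})}S_{D\alpha}\equiv u\bmod 3^k
\]
tends to $3^{1-k}$ as $X\to\infty$.
\end{Thm}

The closest distribution results are those of Smith \cite{Sm} on higher Selmer groups in twist families, and of Koymans and Smith \cite{KS} on $3$-Selmer groups of cubic twists over $\QQ$. Results of this kind concern the $3$-part of $\Sha$, whereas $u$ is the residue of the order of its \emph{prime-to-$3$} part. The weights $\delta_b$ agree with those in Delaunay's heuristics \cite{De}. They arise here from random Hermitian matrices, whose cokernels were studied by Lee \cite{Le}. We do not treat moduli prime to $3$, and we do not decide whether every integer square occurs.

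\bigskip

In Section \ref{background} we fix the local data and, following \cite{Sm}, divide almost all $D$ into products of sets of primes. In Section \ref{selmer} we describe the Selmer groups on such a product by an explicit matrix $M$, in the spirit of Mazur and Rubin \cite{MR}. In Section \ref{value} we show that $S_{D\alpha}$ equals $\Nm\det M$ times a constant and a unit whose variation is controlled. This uses the main conjecture \cite{JLK}, Kato's reciprocity law \cite{Ka}, and the vanishing of a $\mu$-invariant, which we prove.

The theorems are proved in Section \ref{dist}. The point is that each $3$-adic digit of $M$ contains an oscillating term which the unit cannot cancel. The required estimate is proved in Section \ref{sums}. The idea of isolating such terms by differences over cubes of twists is due to Smith \cite{Sm}, and a trilinear estimate of a similar kind appears in \cite{KS}. The Appendix contains two routine computations.

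\section{Background}\label{background}

We fix a non-square $\alpha$ and write $E_D=E_{D,\alpha}$, $\lambda=\sqrt{-3}$ and $\OO=\ZZ_3[\omega]$. Complex conjugation on $\overline\QQ\subset\CC$ is denoted by $\iota$. Implied constants may depend on $\alpha$ and on the fixed integers $d,j$ below.

\subsection{The characters}

The real cube root of $D$ gives an isomorphism $E_D\cong E_1$ over $\overline\QQ$. A fixed $\OO_K$-generator of $H_1(E_1(\CC),\ZZ)$ then identifies the Tate module $T_3E_D$ with $\OO(\psi_D)$, and $E_D[\lambda^j]$ with $(\OO/\lambda^j)(\psi_D)$, where
\[
\psi_D=\psi_1\chi_D:G_K\to\OO^\times,\qquad \chi_D(g)=D^{1/3}/g(D^{1/3})=\omega^{\kappa_D(g)}.
\]
Modulo $\lambda$, $\psi_D$ is the quadratic character $\eta$ of $K(\sqrt\alpha)/K$. Put $L=K(\sqrt\alpha,\sqrt{\overline\alpha})$ and $\eta'(g)=\eta(\iota g\iota)$. There are two cases.
\begin{itemize}
\item In the \emph{generic case}, $\Nm\alpha$ is not a square and $\eta'\ne\eta$.
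\item In the \emph{rational case}, $\Nm\alpha$ is a square. By Hilbert 90 we may change $\alpha$ by a square of $K^\times$ and assume that it is a positive integer. Then $\eta$ extends to the character of $\QQ(\sqrt\alpha)/\QQ$.
\end{itemize}

Fix a finite, $\iota$-stable set $\Sigma_0$ of primes of $K$ which contains those dividing $6\alpha$, and such that the primes above it generate the class group of $K(\sqrt\alpha)$. For every rational prime $p$ not below $\Sigma_0$, fix a decomposition group in $G_\QQ$. In it, choose an inertia element $\tau_p$ with $\chi_p(\tau_p)=\omega$ and a Frobenius element $\sigma_p$ fixing $p^{1/3}$. We attach pairs $(\tau_v,\phi_v)$ to the places $v|p$ of $K$:
\[
(\tau_p,\sigma_p)\ \text{ and }\ (\iota\tau_p^{-1}\iota,\iota\sigma_p\iota)\ \text{ if $p$ splits},\qquad(\tau_p,\sigma_p^2)\ \text{ if $p$ is inert}.
\]
In all cases $\chi_p(\tau_v)=\omega$ and $\chi_p(\phi_v)=1$.

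We call $v$ \emph{active} if $\eta(\phi_v)=1$, and \emph{silent} otherwise. At a silent place, every module with composition factors $\FF_3(\eta)$ has trivial cohomology. At an active place, the local pairing on $H^1(K_v,\FF_3)$ is
\begin{equation}\label{local}
\inv_v(\xi\cup\xi')=\xi(\phi_v)\xi'(\tau_v)-\xi(\tau_v)\xi'(\phi_v),
\end{equation}
for an identification $\frac13\ZZ/\ZZ=\FF_3$ which does not depend on $v$.

\subsection{Local conditions}

Fix $g_0\in G_K$ with $\eta(g_0)=-1$. For any character congruent to $\eta$, a global class in $H^1$ has a unique cocycle vanishing at $g_0$. We identify the class with this cocycle.

Let $D_0\ge1$ and $\Sigma=\Sigma_0\cup\{v|D_0\}$, and put $U=H^1(G_{K,\Sigma},\FF_3(\eta))$. By the choice of $\Sigma_0$, a class in $U$ which is locally trivial on $\Sigma$ is zero. As $\FF_3(\eta)$ is its own Tate dual, Poitou--Tate duality gives the following.
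\begin{itemize}
\item $\Sha^2(G_{K,\Sigma'},\FF_3(\eta))=0$ for every finite $\Sigma'\supset\Sigma$.
\item $U$ has dimension $n_0=1+\#\{v\in\Sigma:\eta|_{G_v}=1\}$. We choose $g_1,\dots,g_{n_0}\in G_K$ such that evaluation at them identifies $U$ with $\FF_3^{n_0}$.
\item For every active $v\notin\Sigma$, there is a unique $\xi_v\in H^1(G_{K,\Sigma\cup\{v\}},\FF_3(\eta))$ with $\xi_v(\tau_v)=1$ and all $\xi_v(g_i)=0$.
\end{itemize}
A local cocycle is called \emph{Kummer} if its class comes from $E_D(K_v)$, or from its $3$-adic completion.

\begin{Lem}\label{forms}
There are finite sets $\B_v\subset G_v$ of bounded size, for $v\in\Sigma$, linear forms $\beta_0,\dots,\beta_{n_0-1}$ on $\OO^{\B}$, where $\B=\bigsqcup\B_v$, and nonzero $\epsilon_1,\dots,\epsilon_{n_0-1}\in\lambda\OO$, with the following properties.
\begin{enumerate}[(i)]
\item For every finite $\OO$-module $N$, evaluation identifies $\prod_{v\in\Sigma}Z^1(G_v,N(\psi_D))$ with the common kernel in $N^\B$ of the forms $\epsilon_i\beta_i$, $i\ge1$.
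\item For $N=\OO/\lambda^j$, the Kummer cocycles are the common kernel of all the $\beta_i$.
\item $\beta_0$ involves only $\B_\lambda$, and has the same kernel on $H^1(K_\lambda,T_3E_D)$ as the dual exponential $\exp^*$.
\end{enumerate}
These data depend only on the classes of $D$ in $K_v^\times/K_v^{\times3}$ for $v\in\Sigma$.
\end{Lem}

{\bf Proof:} The functor $N\mapsto Z^1(G_v,N(\psi_D))$ is represented by an $\OO$-module generated by the evaluation maps. By local duality and the Euler characteristic formula, its rank is $3$ if $v=\lambda$ and $1$ otherwise. Its minimal number of generators exceeds the rank by $1$ if $\eta|_{G_v}=1$, and equals the rank otherwise. Take for $\B_v$ a minimal generating set. The theory of elementary divisors gives (i).

The Kummer cocycles with values in $T_3E_D$ form all of $Z^1$ if $v\ne\lambda$. If $v=\lambda$, they form the kernel of $\exp^*$, a direct summand of corank one. This defines $\beta_0$. Their reductions are the Kummer cocycles modulo $\lambda^j$, which gives (ii). \qed

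\subsection{Boxes}

Let $X$ be large, and put $\ell=\log\log X$, $\ell_1=\lceil\sqrt\ell\rceil$ and $Y=e^{\ell^4}$. Write $D=D_0p_1\cdots p_r$, where $D_0$ is composed of primes $\le Y$ and $Y<p_1\le\dots\le p_r$. Given $D_0$, two primes $p,p'>Y$ are \emph{equivalent} if:
\begin{itemize}
\item they lie in the same interval $((1+\ell^{-2})^m,(1+\ell^{-2})^{m+1}]$, with $m\in\ZZ$;
\item $\sigma_p|_L=\sigma_{p'}|_L$, and $p/p'$ is a cube at every place of $\Sigma$;
\item for corresponding active places $v|p$ and $v'|p'$, we have $\xi(\phi_v)=\xi(\phi_{v'})$ for all $\xi\in U$, and $\xi_v=\xi_{v'}$ on the decomposition groups at $\Sigma$.
\end{itemize}
Let $X_i$ be the class of $p_i$. The \emph{box} of $D$ is $\X=X_1\times\dots\times X_r$, and $x\in\X$ stands for the integer $D(x)=D_0x_1\cdots x_r$. We call $D$ \emph{regular} if:
\begin{enumerate}[(R1)]
\item $D_0$ has at most $\ell_1$ prime factors with multiplicity, $r\le2\ell$, the $p_i$ lie in distinct intervals, and $|X_i|\ge e^{-\ell^2}p_i$;
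\item $\log p_{i+\ell_1}\ge\ell\log p_i$ whenever $i+\ell_1\le r$;
\item at least $\ell/10$ of the $p_i$ split completely in $L$, and at least $\ell^{1/4}$ of $p_1,\dots,p_{\ell_1}$ have no active place;
\item no nonzero $\xi\in U$ satisfies $\xi(\phi_v)=0$ for all active $v|p_1\cdots p_r$.
\end{enumerate}
A box is \emph{good} if it contains a regular integer and all its members are at most $X$. We prove the following in the Appendix.

\begin{Lem}\label{boxes}
The good boxes are disjoint, and they contain all but $o(X)$ of the integers $D\le X$.
\end{Lem}

From now on $\X$ is a good box, and all estimates are uniform in $\X$. We write $E_x$, $\psi_x$, $S(x)$ for $E_{D(x)}$, $\psi_{D(x)}$, $S_{D(x)\alpha}$, and $\EE$ for averages.

The active places above $x_1\cdots x_r$ are indexed by a set $\PP$ which does not depend on $x$. We call its elements \emph{slots}. Each index $i$ has at most two slots, and $\tau_s,\phi_s$ denote the elements attached to the place in the slot $s$.

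In the rational case, let $J$ be the involution of $\FF_3^\PP$ which exchanges the two slots of a split prime and multiplies the slot of an inert prime $p$ by $\eta(\sigma_p)$. For every cocycle $\xi$ with values in $\FF_3(\eta)$ and every $\gamma\in G_\QQ\setminus G_K$, we have
\begin{equation}\label{J}
\big(\xi(\gamma\tau_s\gamma^{-1})\big)_s=-\eta(\gamma)\,J\big(\xi(\tau_s)\big)_s.
\end{equation}
Indeed, $\xi(g\tau g^{-1})=\eta(g)\xi(\tau)$ for $g,\tau\in G_K$ with $\eta(\tau)=1$. So it suffices to take $\gamma=\iota$ for a split prime, and $\gamma=\sigma_p$ for an inert prime $p\equiv-1\ (3)$. In both cases the formula follows from the definitions.

\section{Computing the Selmer groups}\label{selmer}

\subsection{A matrix over a group ring}

Let $\Sigma^*$ consist of $\Sigma$ and the places above all primes in $X_1\cup\dots\cup X_r$, and put $\G=G_{K,\Sigma^*}$. Let $G$ be the Galois group over $K$ of the field generated by the $(p/p')^{1/3}$ with $p,p'$ in the same $X_i$. All places of $\Sigma$ split completely in this field, so the data of Lemma \ref{forms} are constant on $\X$.

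Fix $x^0\in\X$, and put $R=\OO[G]$ and $\Psi(g)=\psi_{x^0}(g)[g]$. The ring $R$ is local, with residue field $\FF_3$. Each $x\in\X$ defines a homomorphism
\[
R\to\OO,\quad f\mapsto f(x),\qquad [g]\mapsto\prod_i\chi_{x_i}(g)/\chi_{x^0_i}(g),
\]
which carries $\Psi$ to $\psi_x$.

Let $\Pi$ consist of $g_1,\dots,g_{n_0}$ and the $\tau_v$ for active $v\in\Sigma^*\setminus\Sigma$. Evaluation identifies $H^1(\G,\FF_3(\eta))$ with $\FF_3^\Pi$. Hence the coboundary $d_\eta$ is injective modulo $3$ on the module $\mathcal C$ of continuous functions $\G\to\ZZ_3$ vanishing on $\Pi\cup\{g_0\}$. Choose a $\ZZ_3$-linear map $h:C(\G^2,\ZZ_3)\to\mathcal C$ with $hd_\eta\equiv1\bmod3$.

For any finitely generated $R$-module $N$, the map $hd_\Psi$ is an automorphism of $\mathcal C\otimes N$, because it is the identity modulo the maximal ideal. So for each $w\in N^\Pi$ there is a unique continuous $c:\G\to N$ with
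\[
c(g_0)=0,\qquad c|_\Pi=w,\qquad hd_\Psi c=0.
\]
It is given by $c=\sum_\pi c_\pi w_\pi$, for functions $c_\pi:\G\to R$ independent of $N$. By uniqueness, every class in $H^1(\G,N(\Psi))$ has this form.

For an active $v\in\Sigma^*\setminus\Sigma$, the maximal pro-$3$ quotient of $G_v$ has generators $\tau_v,\phi_v$ and the single relation $\phi_v\tau_v\phi_v^{-1}=\tau_v^{\Nm v}$. Thus a local cocycle is determined by $c(\tau_v)$ and $c(\phi_v)$, which are subject only to the vanishing of
\[
\rel_v(c)=\Big(\Psi(\phi_v)-\sum_{0\le i<\Nm v}\Psi(\tau_v)^i\Big)c(\tau_v)-(\Psi(\tau_v)-1)c(\phi_v).
\]

\begin{Lem}\label{cocycle}
For finite $N$, the function $c=\sum c_\pi w_\pi$ is a cocycle if and only if all $\rel_v(c)$ and all $\epsilon_i\beta_i(c)$, $i\ge1$, vanish.
\end{Lem}

{\bf Proof:} Necessity is clear. For the converse we induct on the length of $N$. Take a submodule $N_0\cong\FF_3$. By induction, $c\bmod N_0$ is a cocycle. It lifts to $N$ locally: at silent places there is no obstruction, and elsewhere the hypothesis provides a lift. As $\Sha^2(\G,\FF_3(\eta))=0$, it lifts to a global cocycle. After adding a cocycle with values in $N_0$, this lift agrees with $c$ on $\Pi\cup\{g_0\}$. It is then equal to $c$. \qed

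\bigskip

Let $\mathbf M$ be the square matrix over $R$ obtained by applying the forms $\beta_0$, $\epsilon_i\beta_i$ and $\rel_v$ (the rows) to the functions $c_\pi$ (the columns).

\subsection{The matrix $M(x)$}

For $x\in\X$, let $M(x)$ be the square matrix over $\OO$ of size $n=n_0+|\PP|$ defined as follows. Its columns correspond to the specializations at $x$ of the $c_{g_i}$ and the $c_{\tau_s}$. Its rows are the forms
\[
\beta_0(c),\dots,\beta_{n_0-1}(c),\qquad c(\phi_s)-\vartheta_sc(\tau_s)\quad(s\in\PP),\qquad\text{where }\vartheta_s=\frac{\psi_x(\phi_s)-1}{\omega-1}.
\]
At $x$, the form $\rel_v$ becomes $1-\omega$ times the row $s$ if $v$ is the place in the slot $s$. If $v\nmid D(x)$, it becomes $(\psi_x(\phi_v)-\Nm v)c(\tau_v)$. Therefore
\begin{equation}\label{det}
(\det\mathbf M)(x)=\pm(1-\omega)^{|\PP|}\prod_i\epsilon_i\cdot\det M(x)\prod_{\substack{v\in\Sigma^*\setminus\Sigma\text{ active}\\ v\nmid D(x)}}(\psi_x(\phi_v)-\Nm v).
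\end{equation}

Modulo $\lambda$, the column $c_{\tau_v}$ is $\xi_v$ and the $c_{g_i}$ lie in $U$. So, by the definition of a box, the entries of $M(x)\bmod\lambda$ outside the block $\PP\times\PP$ do not depend on $x$. Let $V_0\subset\FF_3^n$ be the kernel of the first $n_0$ rows. For $j\ge1$, put
\[
V_j=V_j(x)=\{w\bmod\lambda:\ w\in\OO^n,\ M(x)w\equiv0\bmod\lambda^j\}.
\]
We view $\xi\in\FF_3^n$ as a cohomology class, and write $\xi^\circ=(\xi(\tau_s))_s\in\FF_3^\PP$ for its slot part.

\begin{Lem}\label{pairing}
\begin{enumerate}[(i)]
\item The kernel of $M(x)$ on $(\OO/\lambda^j)^n$ is $\Sel_{\lambda^j}(E_x/K)$.
\item We have $\dim V_0=|\PP|$, and $\xi\mapsto\xi^\circ$ is injective on $V_1$.
\item There is a linear map $V_0\to\FF_3^n$, $\xi\mapsto\xi^\flat$, which preserves slot parts and is independent of $x$, such that for each $j\ge0$
\[
B_j(\xi,\xi')=\xi'^\flat\cdot\lambda^{-j}M(x)w\bmod\lambda\qquad(w\equiv\xi\bmod\lambda,\quad M(x)w\equiv0\bmod\lambda^j)
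\]
is a well-defined $(-1)^j$-symmetric form on $V_j$. For $j\ge1$, its radical is $V_{j+1}$.
\item In the rational case, $\iota$ acts on $V_j$, with $(\iota\xi)^\circ=-J\xi^\circ$ and $B_j(\iota\xi,\iota\xi')=(-1)^{j+1}B_j(\xi,\xi')$.
\end{enumerate}
\end{Lem}

{\bf Proof:} (i) At a slot we have $E_x(K_v)[3^\infty]=E_x[\lambda]$. So the Kummer cocycles are the multiples of $(\psi_x-1)/(\omega-1)$, and they are cut out by the row $s$. At an active $v\nmid D(x)$ outside $\Sigma$, they are cut out by $c(\tau_v)=0$. Now apply Lemmas \ref{forms} and \ref{cocycle}.

(ii) The group $V_0$ is the Selmer group with no conditions at the slots. Its dual Selmer group consists of the elements of $V_1$ with $\xi^\circ=0$. These lie in $U$ and vanish at every $\phi_s$, so they are zero by (R4). By Poitou--Tate duality the first $n_0$ rows are then independent modulo $\lambda$.

(iii) Let $c$ be the function with coordinates $w$. As $\lambda$ divides $1-\omega$ and the $\epsilon_i$, Lemma \ref{cocycle} shows that $c$ is a cocycle modulo $\lambda^{j+1}$. For each $v$, choose a Kummer cocycle $z_v$ modulo $\lambda^{j+1}$ with $z_v\equiv c\bmod\lambda^j$, and with $z_v(\tau_v)=c(\tau_v)$ at the slots. Consider
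\begin{equation}\label{CT}
\sum_v\inv_v\big(\lambda^{-j}(c-z_v)\cup\xi'\big).
\end{equation}
By \eqref{local}, the slot $s$ contributes $\lambda^{-j}(M(x)w)_s\,\xi'(\tau_s)$. Kummer classes pair trivially with each other. Hence the places of $\Sigma$ contribute a linear combination of the $\lambda^{-j}\beta_i(c)$, with coefficients depending only on the restriction of $\xi'$ to $\Sigma$. The other places contribute nothing. This defines $\xi'^\flat$ and shows that $B_j$ is given by \eqref{CT}.

For $j=0$, we have $B_0(\xi,\xi')-B_0(\xi',\xi)=\sum_v\inv_v(\xi\cup\xi')=0$. For $j\ge1$, \eqref{CT} is, up to sign, the Cassels--Tate pairing of $c\bmod\lambda^j$ with $\xi'$ (see \cite[I.6]{Mi} and \cite{MS}). This pairing is alternating, its kernel on $\Sha$ is the divisible subgroup, and the adjoint of $\lambda$ is $\overline\lambda=-\lambda$. The assertions follow.

(iv) The first formula is \eqref{J}. The second follows from \eqref{CT} by transport of structure, since $\iota$ sends $\lambda$ to $-\lambda$ and inverts $\mu_3$. \qed

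\section{Value as a determinant}\label{value}

The goal of this section is the following formula.

\begin{Prop}\label{formula}
There are $\kappa\in\QQ_3^\times$ and $\mathbf u\in R^\times$ such that, for all $x\in\X$,
\[
S(x)=\kappa\,\nu(x)\Nm\det M(x),\qquad\nu(x)=\nu_0(x)\Nm\mathbf u(x)\in\ZZ_3^\times.
\]
Here $\nu_0(x)\bmod3^m$ is determined by the $x_i\bmod3^{m+1}$ and the $\psi_x(\phi_v)\bmod3^m$ for $v|x_1\cdots x_r$.
\end{Prop}

Together with \eqref{BSD} and Lemma \ref{pairing}(i), it shows that $S(x)\ne0$ exactly when $V_j=0$ for large $j$, and that in this case
\begin{equation}\label{val}
v_3(S(x))=v_\lambda(\det M(x))=\sum_{j\ge1}\dim V_j.
\end{equation}

\subsection{Elliptic units}

Let $K(\mathfrak m)$ denote the ray class field of modulus $\mathfrak m$. Choose an ideal $\ff$ with support $\Sigma^*\setminus\{\lambda\}$ such that $\Psi$ factors through $\Gal(K(3^\infty\ff)/K)$. Choose an ideal $\fa$ prime to $6\ff$ with $\eta(\fa)=-1$. On a curve $E$ with CM by $\OO_K$, let $\theta_\fa$ be Kato's function with divisor $\Nm\fa\cdot(0)-E[\fa]$. Its values at primitive $3^k\ff$-division points give a norm-compatible system of units in the fields $K(3^k\ff)$ \cite[\S15]{Ka}.

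Let $\Phi\equiv\eta$ be a character of $\Gal(K(3^\infty\ff)/K)$ with values in a complete local $\OO$-algebra $R'$. Twist these units, corestrict them to $K$, and divide by the image of $\Nm\fa-\sigma_\fa$, where $\sigma_\fa$ is the Artin symbol. This image is a unit. We obtain a class $z(\Phi)\in H^1(\G,R'(\Phi))$, compatible with change of rings.

The field $K(3^\infty)$ is the $\ZZ_3^2$-extension of $K$. Put $\Lambda_0=\OO[[\Gal(K(3^\infty)/K)]]$, and let $\widetilde\Phi$ be the product of $\Phi$ with the tautological character to $\Lambda_0^\times$. We use two known results, which are also the main inputs of \cite{BF}.
\begin{enumerate}[(A)]
\item \emph{Reciprocity law} \cite[Proposition 15.9]{Ka}. Let $\varpi_x$ be the invariant differential of the given equation of $E_x$, and let $\Omega_x$ generate its period lattice. Then $\exp^*z(\psi_x)=a_x\varpi_x$ with $a_x\in K$. Up to a nonzero constant independent of $x$, we have $\Nm a_x=L_{\Sigma^*}(E_x/K,1)/|\Omega_x|^2$, where the Euler factors at $\Sigma^*$ are omitted.
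\item \emph{Main conjecture} \cite[\S5]{JLK}. Let $\psi=\psi_{x^0}\chi$ for a character $\chi$ of $G$, and put $H^i=H^i(\G,\Lambda_0(\widetilde\psi))$. Then $H^2$ and $H^1/\Lambda_0z(\widetilde\psi)$ are torsion $\Lambda_0$-modules with the same characteristic ideal.
\end{enumerate}
Statement (B) treats one character at a time. To pass to the group ring we need the vanishing of a $\mu$-invariant. The argument is suggested by Coleman's power series \cite{Co}.

\begin{Lem}\label{mu}
The image of $z(\widetilde\psi)$ in $H^1(\G,(\Lambda_0/\lambda)(\widetilde\psi))$ is nonzero.
\end{Lem}

{\bf Proof:} Let $E$ be a sextic twist of $E_1$ with good reduction at $\lambda$, and let $\breve K$ be the completed maximal unramified extension of $K_\lambda$. View $\eta$ as a nontrivial character of $\Gal(K(3^k\ff)/K(3^k))=(\OO_K/\ff)^\times$, for large $k$. For a primitive $\ff$-division point $Q$, put
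\[
f(P)=\prod_{a\in(\OO_K/\ff)^\times}\theta_\fa(P+aQ)^{\eta(a)}.
\]
Changing $Q$ replaces $f$ by $f^{\pm1}$. Suppose that the image vanishes. Restricting its component at level $K(3^k)$ to $K(3^k\ff)$, we find that $f(P_k)$ is a cube in $K(3^k\ff)\subset\breve K(P_k)$, for a primitive $3^k$-division point $P_k$.

The divisor of $f$ is supported on nonzero points of $E[\fa\ff]$, which remain distinct and nonzero modulo $\lambda$. The normalizing constant of $\theta_\fa$ cancels in $f$. Thus $f$ is a unit power series in the parameter $t$ of the formal group. Its reduction $\overline f$ has a simple pole at $P-Q$ for $0\ne P\in E[\fa]$. Hence $d\overline f\ne0$, so $\overline f\notin\overline\FF_3[[t^3]]$.

The formal group is a Lubin--Tate group for $K_\lambda$. So $t(P_k)$ is a uniformizer of $\breve K(P_k)$, whose ring of integers modulo $\lambda$ is $\overline\FF_3[t]/(t^{e_k})$, with $e_k\to\infty$. Cubes in this ring are polynomials in $t^3$. For large $k$ this is a contradiction. \qed

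\subsection{Proof of Proposition \ref{formula}}

Put $\Lambda=\Lambda_0[G]$. The complex $R\Gamma(\G,\Lambda(\widetilde\Psi))$ is perfect and commutes with base change. The module $\FF_3(\eta)$ has cohomology only in degrees $1$ and $2$, with $\dim H^1=\dim H^2+1$. So the complex is represented by a matrix $\mathbf A:\Lambda^{m+1}\to\Lambda^m$ in these degrees. Let $\mathbf m\in\ker\mathbf A$ be its vector of signed maximal minors, and let $z=z(\widetilde\Psi)\in\ker\mathbf A$.

Apply a character $\chi$ of $G$. Since $\Lambda_0$ is factorial, $H^1$ is generated by $\mathbf m_\chi/\gcd(\mathbf m_\chi)$, and the characteristic ideal of $H^2$ is generated by $\gcd(\mathbf m_\chi)$. By (B), $z_\chi$ is a unit multiple of $\mathbf m_\chi$. Hence $z=\mathbf u'\mathbf m$ for some $\mathbf u'\in\Lambda[1/3]$ whose components are all units of $\Lambda_0$.

By Lemma \ref{mu}, some coordinate of $\mathbf m$ has nonzero augmentation in $\Lambda_0/\lambda$. This coordinate is not a zero divisor in $\Lambda/\lambda$, and its product with $\mathbf u'$ lies in $\Lambda$. Therefore $\mathbf u'\in\Lambda$, and $\mathbf u'\in\Lambda^\times$ because $\Lambda$ is local.

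We now specialize from $\Lambda$ to $R$. Consider the functor on finite $R$-modules
\[
N\longmapsto\{c\in H^1(\G,N(\Psi)):\ \beta_0(c)=0\}.
\]
By Lemma \ref{cocycle}, it is the kernel of $\mathbf M$. It is also the kernel of the square matrix formed by $\mathbf A$ and a row representing $\beta_0$, whose determinant is $\pm\beta_0(\mathbf m)$. The transposes of these two matrices present the same $R$-module, so their determinants generate the same Fitting ideal. As $R$ is local, we get
\begin{equation}\label{zeta}
\beta_0(z(\Psi))=\mathbf u''\det\mathbf M,\qquad\mathbf u''\in R^\times.
\end{equation}

Put $q_x=D(x)/D(x^0)$. The isomorphism $E_x\cong E_{x^0}$ is defined over $K_v$ for every $v\in\Sigma$, and it identifies $\varpi_x$ with $q_x^{-1/3}\varpi_{x^0}$. So the Tamagawa numbers, the Euler factors at $\Sigma$, and the ratio of $|\Omega_x|^2$ to the N\'eron period are constant on $\X$. Here we also use that the places above the $x_i$ have reduction type IV, with Tamagawa number $3$ if they are active and $1$ if they are silent. The silent places given by (R3) show that $E_x(K)_{tor}=0$.

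By (A) and Lemma \ref{forms}(iii), $S(x)$ is therefore a nonzero constant times
\[
q_x^{2/3}\,\Nm\beta_0(z(\psi_x))\prod_{v\in\Sigma^*\setminus\Sigma,\ v\nmid D(x)}\Nm\Big(1-\frac{\psi_x(\phi_v)}{\Nm v}\Big)^{-1},
\]
with the cube root taken in $\ZZ_3^\times$. Insert \eqref{zeta} and \eqref{det}. The Euler factors at the active places cancel, up to powers of $\Nm v$. At a silent place, $1-\Psi(\phi_v)/\Nm v$ is a unit of $R$. The proposition follows with
\[
\mathbf u=\mathbf u''\prod_{\substack{v\in\Sigma^*\setminus\Sigma\\ \text{silent}}}\Big(1-\frac{\Psi(\phi_v)}{\Nm v}\Big)^{-1},\qquad
\nu_0(x)=q_x^{2/3}\prod_{\substack{v|x_1\cdots x_r\\ \text{active}}}(\Nm v)^{-2}\prod_{\substack{v|x_1\cdots x_r\\ \text{silent}}}\Nm\Big(1-\frac{\psi_x(\phi_v)}{\Nm v}\Big).
\]
\qed

\section{Distribution of the squares}\label{dist}

Let $C$ be a $\PP\times\PP$ matrix over $\FF_3$, and let $j\ge0$. Put $\langle C,H\rangle=\sum_{s,t\in\PP}C_{ts}H_{ts}\bmod\lambda$, and
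\[
\widetilde C=C+(-1)^jC^T,\qquad
\widehat C=\begin{cases}\widetilde C&\text{in the generic case},\\ \widetilde C-(-1)^jJ\widetilde CJ&\text{in the rational case}.\end{cases}
\]
We call $C$ \emph{$j$-oscillating} if $\widehat C_{ts}\ne0$ for two slots whose indices differ by at least $2\ell_1$. We prove the following in Section \ref{sums}.

\begin{Prop}\label{osc}
Fix $j$, and let $C$ be $j$-oscillating.
\begin{enumerate}[(i)]
\item If $j=0$, then $\EE_x\,\omega^{\langle C,M(x)\rangle}\ll e^{-\ell^3}$.
\item Let $j\ge1$, and let $f:\X\to\CC$ satisfy $|f|\le1$. Suppose that $f(x')=\omega^{\langle C,H\rangle}f(x)$ whenever
\[
\nu(x')\equiv\nu(x),\qquad M(x')\equiv M(x)+\lambda^jH\pmod{\lambda^{j+1}},
\]
with $H$ supported on $\PP\times\PP$. Then $\EE_xf(x)\ll e^{-\ell^3}$.
\end{enumerate}
\end{Prop}

Since $n\ll\ell$, these bounds can be summed over all matrices $C$ and all chains of $j$ subspaces of $\FF_3^n$: there are only $e^{O(\ell^2)}$ of them.

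\subsection{The first Selmer group}

We call a vector in $\FF_3^\PP$ \emph{spread} if it has at least $\ell^{2/3}$ nonzero entries. We call $x$ \emph{typical} if $\xi^\circ$ is zero or spread for every $\xi\in V_0$ such that $M(x)\xi$ has at most one nonzero entry.

\begin{Lem}\label{first}
All but a proportion $o(1)$ of the $x\in\X$ are typical. In the generic case, for fixed $d$, the average number of injections $\FF_3^d\to V_1(x)$ tends to $3^{d(d-1)/2}$.
\end{Lem}

{\bf Proof:} For $\xi_1,\dots,\xi_d\in V_0$ and $y_1,\dots,y_d\in\FF_3^\PP$, the proportion of $x$ with $M(x)\xi_i=y_i$ for all $i$ is
\begin{equation}\label{fourier}
3^{-d|\PP|}\sum_{r_1,\dots,r_d\in\FF_3^\PP}\EE_x\,\omega^{\sum_ir_i\cdot(M(x)\xi_i-y_i)}.
\end{equation}
Up to a constant, the exponent is $\langle C,M(x)\rangle$ with $C=\sum r_i\otimes\xi_i^\circ$. The $0$-oscillating terms contribute $O(e^{-\ell^3})$.

For any other term, $\widehat C$ is a symmetric matrix of rank at most $4d$, in which rows whose indices differ by at least $4\ell_1$ have disjoint supports. It is therefore supported on $\mathcal E\times\mathcal E$ for a set $\mathcal E$ of $O(\ell_1)$ slots. There are $e^{o(\ell)}$ such matrices of bounded rank.

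Take $d=1$ and $\xi^\circ\ne0$. In the generic case, the linear map $r\mapsto\widehat C$ is injective. In the rational case, it can be identified with
\[
r\longmapsto r^+\otimes(\xi^\circ)^-+(\xi^\circ)^+\otimes r^-,
\]
where $\pm$ denotes the components in the eigenspaces of $J$. By (R3), both eigenspaces have dimension at least $\ell/10$. So in both cases the map has rank at least $\ell/10$, and \eqref{fourier} is at most $3^{-\ell/10}e^{o(\ell)}$. There are $e^{o(\ell)}$ pairs $(\xi,y)$ such that $\xi^\circ$ is not spread and $y$ has at most one nonzero entry. This proves the first assertion.

For the second, take all $y_i=0$. By Lemma \ref{pairing}(ii), we may assume that the $\xi_i^\circ$ are independent. Let $W$ be their span. Then $\widehat C=0$ exactly when $r_i=\sum_{i'}A_{ii'}\xi_{i'}^\circ$ for an alternating matrix $A$. These $3^{d(d-1)/2}$ terms of the sum equal $1$, because $B_0$ is symmetric. It follows that \eqref{fourier} is always at most $3^{-d|\PP|}e^{o(\ell)}$.

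Among all $3^{d|\PP|}$ tuples in $V_0^d$, only a proportion $3^{-|\PP|}e^{o(\ell)}$ have a nontrivial combination whose slot part is not spread. They contribute $o(1)$. For the other tuples we have $W\cap\FF_3^{\mathcal E}=0$. The image of $\widehat C$ in $(\FF_3^\PP/W)^{\otimes2}$ is zero, so a matrix $\widehat C$ supported on $\mathcal E\times\mathcal E$ must vanish. Thus \eqref{fourier} equals $3^{-d|\PP|+d(d-1)/2}+O(e^{-\ell^3})$, and we sum over the tuples. \qed

\subsection{The higher Selmer groups}

\begin{Lem}\label{higher}
Fix $j\ge1$. Given $V_1,\dots,V_j$, the form $B_j$ is uniformly distributed among the forms on $V_j$ with the symmetries of Lemma \ref{pairing}(iii) and (iv), up to an error $o(1)$ in the total variation of the joint law.
\end{Lem}

{\bf Proof:} By Lemma \ref{first}, we may restrict to chains in which every nonzero element of $V_1$ has spread slot part. We identify $V_1$ with its image in $\FF_3^\PP$. A nontrivial character of the space of forms is given by a nonzero tensor $C\in V_j\otimes V_j$ with the same symmetries. Then $\widehat C=\pm C$. A nonzero column of $C$ lies in $V_j$, so it is spread, and $C$ is $j$-oscillating.

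Let $f(x)$ be the value of this character at $B_j$ if $x$ has the given chain, and let $f(x)=0$ otherwise. By Lemma \ref{pairing}(iii), $f$ satisfies the hypothesis of Proposition \ref{osc}(ii). We conclude by Fourier inversion, summing the errors over all chains and forms. \qed

\bigskip

If $S(x)\ne0$, let $e(x)$ be the least $e\ge0$ with $V_{e+1}=0$. Equivalently, it is the least $e$ for which $\lambda^eM(x)^{-1}$ is integral.

\begin{cor}\label{tight}
In the generic case, the proportion of $x$ with $v_3(S(x))=2b$ tends to $\delta_b$. In both cases, for every $\varepsilon>0$ there is an $e_0$ such that the proportion of $x$ with $S(x)\ne0$ and $e(x)>e_0$ is at most $\varepsilon+o(1)$.
\end{cor}

{\bf Proof:} Consider the generic case. The moments in Lemma \ref{first} are the limiting moments of the kernel of a uniform symmetric matrix over $\FF_3$. By Wood \cite[Theorem 8.3]{Wo}, moments of size at most $3^{d(d-1)/2}$ determine the limiting law. With Lemma \ref{higher}, this shows that any finite initial part of the sequence $(\dim V_j)_{j\ge1}$ has the same limiting law as that of the sequence $(d_j)$ in Lemma \ref{herm} below. That lemma and \eqref{val} give the first assertion. The second follows, since $e(x)\le v_3(S(x))$ and $\sum\delta_b=1$.

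In the rational case, write $V_j=V_j^+\oplus V_j^-$ according to the action of $\iota$. For odd $j$, $B_j$ is a uniform pair of alternating forms on $V_j^+$ and $V_j^-$. For even $j$, it is a uniform pairing between them. The radical of a uniform alternating form has average size at most $4$, so $\dim V_2$ is bounded in probability.

If $\dim V_j\ge2$, then one of the two spaces of forms is nonzero. So the dimension drops within two steps with probability at least $2/3$. If $\dim V_j=1$, then all later forms vanish and $S(x)=0$. This gives the second assertion. \qed

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

Let $\rho$ be a character of $\QQ_3^\times$ which is trivial on $-1$ and $3$ and has order $3^k$, with $k\ge1$. Then $\rho(1+3^kt)=\omega^{\pm t}$ for $t\in\ZZ_3$, with a fixed sign. Fix $e\ge0$ and a set $\mathcal N\subset\ZZ$. Let $\X'$ be the set of $x$ with $S(x)\ne0$, $e(x)=e$ and $v_3(S(x))\in\mathcal N$. We claim that
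\begin{equation}\label{weyl}
\sum_{x\in\X'}\rho(S(x))=o(|\X|).
\end{equation}

Put $j=e+2k$. For $x\in\X'$, let $C(x)$ be the transpose of the $\PP\times\PP$ block of $\lambda^eM(x)^{-1}\bmod\lambda$. We first show that $C=C(x)$ is $j$-oscillating if $x$ is typical.

For $r\in\FF_3^\PP$, the vector $\xi_r=\lambda^eM(x)^{-1}r\bmod\lambda$ lies in $V_e$. By Lemma \ref{pairing}(iii), it satisfies $B_e(\xi_r,\xi')=r\cdot\xi'^\circ$ for all $\xi'\in V_e$. In particular,
\[
B_e(\xi_r,\xi_{r'})=r\cdot C^Tr',
\]
so $C^T=(-1)^eC$. In the rational case, Lemma \ref{pairing}(iv) shows that $\xi_{Jr}\equiv(-1)^e\iota\xi_r$ modulo the radical of $B_e$. Hence $JCJ=(-1)^{e+1}C$. As $j\equiv e\ (2)$, we get $\widehat C=\pm C$ in both cases.

Next, $C\ne0$. If $e\ge1$, choose $0\ne\xi'\in V_e$ and $r$ with $r\cdot\xi'^\circ\ne0$. Then $\xi_r\ne0$, and so $\xi_r^\circ\ne0$. If $e=0$, the $\xi_r$ fill $V_0$, whose dimension $|\PP|$ exceeds $n_0$. In either case $\xi_r^\circ\ne0$ for some basis vector $r$. Since $M(x)\xi_r$ has at most one nonzero entry, $\xi_r^\circ$ is spread. It is a row of $C$, so $C$ is $j$-oscillating.

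Now fix a $j$-oscillating matrix $C$. Put $f(x)=\rho(S(x))$ if $x\in\X'$ and $C(x)=C$, and put $f(x)=0$ otherwise. Suppose that $f(x)\ne0$, and that $x'$ and $H$ are as in Proposition \ref{osc}(ii). Then
\[
M(x)^{-1}M(x')\equiv1+\lambda^{2k}\big(\lambda^eM(x)^{-1}\big)H\pmod{\lambda^{2k+1}}.
\]
It follows that $x'\in\X'$ and $C(x')=C$. Taking determinants and using Proposition \ref{formula}, we get
\[
S(x')/S(x)\equiv1+2(-3)^k\langle C,H\rangle\pmod{3^{k+1}}.
\]
So Proposition \ref{osc}(ii) applies to $f$, with the matrix $\pm C$. Summing over $C$ and using Lemma \ref{first} gives \eqref{weyl}.

By Corollary \ref{tight}, we may drop the condition $e(x)=e$ from \eqref{weyl}. The prime-to-$3$ part of a nonzero square lies in $1+3\ZZ_3$, and $\rho$ runs through all the nontrivial characters of this group. We now sum over the good boxes, using Lemma \ref{boxes}, and apply orthogonality of characters.

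Taking $\mathcal N=\{2b\}$ and using Corollary \ref{tight}, we obtain Theorem \ref{thm1}. Its last sentence holds because, on a good box, being cube-free and prime to $6\alpha$ depends only on $D_0$.

Taking $\mathcal N=\ZZ$ gives Theorem \ref{thm2}, provided that $S_{D\alpha}\ne0$ for a set of $D$ of positive lower density. In the generic case we have just proved this. In the rational case, \cite[Theorem 1.5]{KS} shows that the $3^\infty$-Selmer group of $E_D/\QQ$ is finite for at least $31\%$ of all $D$. For these $D$ the central value is nonzero, by \cite[Theorem 1.1]{BT}. \qed

\section{Character sum computations}\label{sums}

In this section $C$ is $j$-oscillating. We fix indices $a,a'$ with $a'\ge a+2\ell_1$ such that $\widehat C$ is nonzero between their slots. We write $s$ for the slots of $a$, and $t$ for the slots of $a'$. By (R3), we can choose a set $I_0$ of $j$ indices $i\le\ell_1$ which have no slots.

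\subsection{A bilinear estimate}

Choose distinct $y_i,y_i'\in X_i$ for each $i\in I_0$. Let $A=\FF_3[T_i:i\in I_0]/(T_i^2)$, and let $\tp:A\to\FF_3$ be the coefficient of $\prod T_i$. We make $A$ an $R$-algebra by
\[
[g]\longmapsto\prod_{i\in I_0}\big(1+(\kappa_{y_i'}(g)-\kappa_{y_i}(g))T_i\big).
\]
For $p\in X_a$, let $\tau_{s,p},\phi_{s,p}$ be the elements attached to the place above $p$ in the slot $s$, and let $c_{s,p}:\G\to A$ be the image of $c_{\tau_{s,p}}$. We use the same notation for $q\in X_{a'}$. Put
\[
\Phi(p,q)=\sum_{s,t}\tp\big(C_{ts}\,c_{s,p}(\phi_{t,q})+C_{st}\,c_{t,q}(\phi_{s,p})\big).
\]
If $j=0$, we allow any fixed linear combination of the $\kappa_p(\phi_{t,q})$ and $\kappa_q(\phi_{s,p})$ to be added to $\Phi$.

\begin{Lem}\label{bilinear}
Let $f$ and $f'$ be functions on $X_a$ and $X_{a'}$, bounded by $1$, and supported on primes at whose active places the Galois action on $A(\Psi)$ is trivial. Then
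\[
\EE_{p,q}\,f(p)f'(q)\,\omega^{\Phi(p,q)}\ll Y^{-1/7}.
\]
\end{Lem}

{\bf Proof:} \emph{Step 1: reduction to cocycles.} Let $*$ be the involution $T_i\mapsto-T_i$. The pairing $(m,m')\mapsto\tp(mm'^*)$ makes $A(\Psi)$ its own Tate dual. Let $\Sigma'$ consist of $\Sigma$ and the places above the $y_i,y_i'$, which are silent. The group $U'=H^1(G_{K,\Sigma'},A(\Psi))$ has order $e^{O(\ell)}$.

Sort the active places $v$ in question by the map $\xi\mapsto\xi(\phi_v)$ on $U'$, and fix a place $v_0$ in each class. For $v\ne v_0$ in that class, Poitou--Tate duality gives a cocycle $\xi$, unramified outside $\Sigma'\cup\{v,v_0\}$, with $\xi(\tau_v)=1$ and $\xi(\tau_{v_0})=-1$. For $v=v_0$ we take $\xi=0$. Then
\[
\xi=c_{\tau_v}-c_{\tau_{v_0}}+\sum_i\xi(g_i)c_{g_i}.
\]
Sort the places further by the values of $\xi$ on the $g_i$ and on $\B$. If $v,v'$ are now in the same class, then $c_{\tau_v}-c_{\tau_{v'}}$ is a cocycle which is locally trivial on $\Sigma$ and unramified outside $\Sigma'\cup\{v,v'\}$.

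Let $L'=L((y_i'/y_i)^{1/3}:i\in I_0)$. We split the supports of $f$ and $f'$ into $e^{O(\ell)}$ parts, according to the classes of the active places and the restriction of $\sigma_p$, respectively $\sigma_q$, to $L'$. Fix one part of each support, with base points $p_0$ and $q_0$. Put $\xi_{s,p}=c_{s,p}-c_{s,p_0}$ and $\xi_{t,q}=c_{t,q}-c_{t,q_0}$.

\medskip

\emph{Step 2: reciprocity.} The local invariants of $\xi_{s,p}\cup\xi_{t,q}$ sum to zero. By \eqref{local}, this says that
\[
\tp\big(\xi_{s,p}(\phi_{t,q})-\xi_{s,p}(\phi_{t,q_0})\big)=(-1)^j\tp\big(\xi_{t,q}(\phi_{s,p})-\xi_{t,q}(\phi_{s,p_0})\big).
\]
So, up to functions of $p$ alone or of $q$ alone, the sum defining $\Phi$ equals $\sum_{s,t}\widetilde C_{ts}\tp\xi_{s,p}(\phi_{t,q})$.

Let $F\subset L'$ be the fixed field of $\sigma_q$. This last sum is $\Theta_p(\sigma_q)$ for a character $\Theta_p:G_F\to\FF_3$. If $q$ splits in $K$, this holds because the action on $A(\Psi)$ is trivial on $G_F$ or on $\iota G_F\iota$, according to the slot $t$. If $q$ is inert, then $[L':F]=2$, and we compose with the transfer $G_F\to G_{L'}^{ab}$, which sends $\sigma_q$ to $\sigma_q^2=\phi_{t,q}$.

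For $j=0$, we include the additional terms in $\Theta_p$. We treat $\kappa_p(\phi_{t,q})$ in the same way as above, and we note that $\kappa_q(\phi_{s,p})$ is given by a Dirichlet character of $q$ modulo $p$. On $G_{L'}$, these terms are restrictions of characters of $G_K$.

\medskip

\emph{Step 3: $\Theta_p\ne\Theta_{p'}$ for $p\ne p'$.} Leave aside the additional terms for the moment, and put $\xi^t=\sum_s\widetilde C_{ts}(c_{s,p}-c_{s,p'})$. For $g\in G_{L'}$ we have
\[
(\Theta_p-\Theta_{p'})(g)=\tp\xi^t(g)+\tp\xi^{t'}(\gamma g\gamma^{-1}).
\]
If $q$ splits, then $\gamma=\iota$ and $t,t'$ correspond to its two places; the term of a silent place is omitted. If $q$ is inert, then $\gamma=\sigma_{q_0}$ and $t'=t$.

Choose $h_i\in\Gal(L'/L)$ acting on $A(\Psi)$ as $1+T_i$, and put $\partial=\prod_i(h_i-h_i^{-1})$. This element acts on $A(\Psi)$ as $2^j\prod T_i$, and conjugation by $\gamma$ multiplies it by $(-1)^j$. Denote reduction to $\FF_3(\eta)$ by a bar. The value of $\Theta_p-\Theta_{p'}$ at $\partial g\in G_{L'}^{ab}$ is then $2^j$ times
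\begin{equation}\label{residual}
\overline{\xi^t}(g)+(-1)^j\,\overline{\xi^{t'}}(\gamma g\gamma^{-1}).
\end{equation}
We have $\tau_{s,p}\in G_{L'}$ and $\overline{\xi^t}(\tau_{s,p})=\widetilde C_{ts}$.

In the generic case, at least one of the two terms in \eqref{residual} is a nonzero function of $g$. Under conjugation by $G_K$ they transform by the distinct characters $\eta$ and $\eta'$, so they cannot cancel.

In the rational case, \eqref{J} shows that \eqref{residual} takes the value $\widehat C_{ts}$ at $\tau_{s,p}$. This is nonzero for some $s$, because $J\widehat CJ=\pm\widehat C$ and $\widehat C$ is nonzero between the slots of $a$ and $a'$.

For $j=0$, the additional terms are invariant under conjugation by $G_K$. As $\eta$ and $\eta'$ are nontrivial, they cannot cancel \eqref{residual}.

\medskip

\emph{Step 4: the estimate.} Let $Q=\max X_{a'}$. The field $F$ has bounded degree. Both $F$ and $\Theta_p$ are unramified outside $\Sigma'$ and the primes dividing $pp_0$. By (R1) and (R2), the discriminant of $F$ and the norm of a modulus of $\Theta_p$ are $Q^{o(1)}$.

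Each $\sigma_q$ is a Frobenius element at a prime of $F$ of norm $q$. Let $\mathcal T$ be the sum over our two parts. We apply Cauchy--Schwarz in $q$ and extend the outer sum to all ideals $\fb$ of $F$, with each character set equal to zero at ideals not prime to its modulus. This gives
\[
|\mathcal T|^2\ll|X_{a'}|\sum_{p,p'}\Big|\sum_{\fb}\omega^{\Theta_p(\fb)-\Theta_{p'}(\fb)}e^{-\Nm\fb/Q}\Big|
\ll|X_{a'}|\big(|X_a|\,Qe^{O(\ell)}+|X_a|^2Q^{2/3}\big).
\]
For $p=p'$ we have bounded the number of ideals of given norm by a divisor function. For $p\ne p'$ we have used Step 3, Mellin inversion, and the convexity bound on the line $\Re s=1/2$ \cite[Chapter 5]{IK}. By (R1), we get $|\mathcal T|\ll|X_a||X_{a'}|\,e^{O(\ell^2)}Y^{-1/6}$. Summing over the parts proves the lemma. \qed

\subsection{Proof of Proposition \ref{osc}}

Put $I=I_0\cup\{a,a'\}$, and fix the coordinates of $x$ outside $I$. We will use the factorization
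\begin{equation}\label{factor}
\psi_x(\phi_v)=\psi_{D_0}(\phi_v)\prod_i\chi_{x_i}(\phi_v).
\end{equation}
For $j=0$, the exponent $\langle C,M(x)\rangle$ equals $\Phi(x_a,x_{a'})$ up to functions of one variable. The additional terms come from the $\vartheta_s$, by \eqref{factor}. So (i) follows from Lemma \ref{bilinear}.

Let $j\ge1$. For a function of $x$, let $\Delta_i$ be the operator which subtracts the value obtained by replacing $x_i$ by $x_i^0$, and put $\Delta=\prod_{i\in I}\Delta_i$. Then $1-\Delta$ sends any function to a sum of $2^{j+2}-1$ functions, each of which is independent of some $x_i$ with $i\in I$.

For $\mathbf f\in R$, a difference of $\mathbf f(x)$ in $m$ distinct variables is divisible by $\lambda^m$. Moreover, its alternating sum over $\prod_{i\in I_0}\{y_i,y_i'\}$ is congruent to
\begin{equation}\label{top}
\pm\lambda^j\tp(\mathbf f_A)\pmod{\lambda^{j+1}},
\end{equation}
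where $\mathbf f_A$ is the image of $\mathbf f$ in $A$ and the sign is fixed. Both statements are clear for $\mathbf f=[g]$, and they follow in general by linearity.

Let $M'(x)$ be $M(x)$ with the terms $\vartheta_s$ omitted. Each entry of $M'(x)$ has the form $\mathbf f(x)$, where $\mathbf f\in R$ depends only on the primes, if any, which index its row and its column. The indices in $I_0$ have no slots. Hence
\[
\Delta\mathbf u(x)\equiv0,\qquad\Delta M'(x)\equiv\lambda^jH(x)\pmod{\lambda^{j+1}},
\]
where $H(x)$ is supported on the entries which join a slot of $a$ to a slot of $a'$.

We partition the points $x$ according to the following data:
\begin{itemize}
\item the terms of $(1-\Delta)M'(x)$ and $(1-\Delta)\mathbf u(x)$, modulo $\lambda^{j+1}$;
\item the primes $x_i$, and the factors in \eqref{factor} for all $v|x_1\cdots x_r$, modulo $3^{j+2}$.
\end{itemize}
There are $e^{O(\ell^2)}$ parts. On each part, $\nu(x)$ and $M(x)-\lambda^jH(x)$ are constant modulo $\lambda^{j+1}$. So $f$ is a constant multiple of $\omega^{\langle C,H(x)\rangle}$ there.

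Each datum is independent of some $x_i$ with $i\in I$. For the second kind, this is because it involves at most two variables, while $|I|\ge3$. So the indicator function of a part is a product $\prod_{i\in I}f_i$ of indicator functions, with $f_i$ independent of $x_i$. For $i\in I_0$, we put the conditions on $\chi_{x_i}(\phi_v)$ into $f_{a'}$ when $v|x_a$, and into $f_a$ when $v|x_{a'}$.

We apply Cauchy--Schwarz once in each variable of $I_0$. This removes the factors $f_i$ with $i\in I_0$. By \eqref{top}, we obtain
\[
\Big|\EE_x\,\omega^{\langle C,H(x)\rangle}\prod_{i\in I}f_i(x)\Big|^{2^j}\le\EE_{y,y'}\Big|\EE_{p,q}\,f_{y,y'}(p)f'_{y,y'}(q)\,\omega^{\pm\Phi(p,q)}\Big|.
\]
Here $f_{y,y'}$ and $f'_{y,y'}$ are bounded by $1$. They collect the factors $f_{a'}$ and $f_a$ at all vertices of the cube $\prod\{y_i,y_i'\}$, together with the terms of $H$ involving $x_a^0$ or $x_{a'}^0$. In particular, they vanish unless $\chi_{y_i}$ and $\chi_{y_i'}$ agree at the active places of $p$, respectively $q$, for every $i\in I_0$. This is the support condition of Lemma \ref{bilinear}.

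The terms with $y_i=y_i'$ for some $i$ contribute $O(e^{\ell^2}/Y)$, and the others contribute $O(Y^{-1/7})$. Summing over the parts, we get $\EE_xf\ll e^{O(\ell^2)}Y^{-1/(7\cdot2^j)}\ll e^{-\ell^3}$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{boxes}}

All members of a good box have the same box, so the good boxes are disjoint. The members of the box of a regular integer differ by a factor at most $e^{2/\ell}$. So it suffices to show that almost all $D\le X$ are regular.

The bounds on the numbers of prime factors in (R1) follow from the Tur\'an--Kubilius inequality. So does (R3), together with the Chebotarev theorem for $L$. For the second part of (R3), we count prime factors with $\log\log p\le\ell^{1/3}$, and use that some element of $\Gal(L/K)$ has $\eta=\eta'=-1$.

Each of our intervals above $Y$ has $\sum1/p\ll\ell^{-2}$. So the proportion of $D$ with two of the $p_i$ in one interval is $O(\ell^{-1})$. For a given $D_0$, there are $e^{O(\ell)}$ classes of primes up to $X$. The primes $p$ whose class has fewer than $e^{-\ell^2}p$ elements therefore have $\sum1/p\le e^{O(\ell)-\ell^2}$. Multiplying by $X/D_0$ and summing over $D_0$ completes (R1).

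If (R2) fails, then $D$ has $\ell_1$ distinct prime factors in one of $O(\ell)$ ranges, each with $\sum1/p\ll\log\ell$. The proportion of such $D$ is $\ll\ell\cdot O(\log\ell)^{\ell_1}/\ell_1!=o(1)$.

For (R4), fix $D_0$ and $0\ne\xi\in U$. The restriction of $\xi$ to $G_L$ is a nontrivial cubic Hecke character $\theta$, whose conductor has norm $e^{O(\ell^5)}$. The standard upper bound near $s=1$ gives $L(1+1/\log X,\theta)\ll\ell^{O(1)}$. Comparing with the zeta function of $L$, we find that $\sum1/\Nm\mathfrak P\gg\ell$, the sum being over the degree one primes with $\theta(\mathfrak P)\ne1$ and $Y<\Nm\mathfrak P\le\sqrt X$.

If $\xi$ violates (R4), then $D$ is divisible by none of the rational primes below these $\mathfrak P$. By the upper bound sieve, there are $O(e^{-c\ell}X/D_0)$ such $D$, for some $c>0$. There are $e^{O(\ell_1)}$ choices of $\xi$, and $\sum1/D_0\ll\log Y$. The total is $o(X)$. \qed

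\subsection{Hermitian determinants}

\begin{Lem}\label{herm}
Put $d_0=m$. Given $d_0,\dots,d_j$, let $d_{j+1}$ be the corank of a uniform $(-1)^j$-symmetric $d_j\times d_j$ matrix over $\FF_3$. As $m\to\infty$, the probability that $\sum_{j\ge1}d_j=2b$ tends to $\delta_b$. Moreover, $\sum_b\delta_b=1$.
\end{Lem}

{\bf Proof:} A Haar-random matrix over $\OO$ with $\overline H^T=\pm H$ reduces to a uniform $\pm$-symmetric matrix. Given the reduction, the Schur complement on its radical is $\lambda$ times a Haar-random matrix of the opposite sign. So $\sum_{j\ge1}d_j$ has the law of $2v_3(\det H)$, where $H$ is a Haar-random Hermitian $m\times m$ matrix.

Put $Z_m=\EE\,t^{v_3(\det H)}$ for $0<t<1$, and consider the first row of $H$.
\begin{itemize}
\item If $H_{11}$ is a unit, we split off a block of size $1$.
\item If $3|H_{11}$ and another entry of the row is a unit, we split off a unimodular block of size $2$.
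\item In the remaining case, which has probability $3^{-m}$, we divide the first row by $\lambda$ and the first column by $\overline\lambda$. The result is again Haar-random.
\end{itemize}
Thus $Z_0=1$ and
\[
Z_m=\tfrac23Z_{m-1}+\tfrac13(1-3^{1-m})Z_{m-2}+3^{-m}tZ_m.
\]
By induction,
\[
Z_m=\prod_{\substack{1\le i\le m\\ i\text{ odd}}}\frac{1-3^{-i}}{1-3^{-i}t}.
\]
By Euler's identity, the limit of this product is $\sum_b\delta_bt^b$. Its value at $t=1$ is $1$. \qed

\begin{small}
\begin{thebibliography}{RVZ}
\bibitem[BF]{BF} A. Burungale, M. Flach, \emph{The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication}, Camb. J. Math. 12 (2024); arXiv:2206.09874.
\bibitem[BT]{BT} A. Burungale, Y. Tian, \emph{A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin}, arXiv:2506.03465.
\bibitem[C]{C} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1. IV}, J. reine angew. Math. 211 (1962).
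\bibitem[Co]{Co} R. Coleman, \emph{Division values in local fields}, Invent. Math. 53 (1979).
\bibitem[De]{De} C. Delaunay, \emph{Heuristics on Tate--Shafarevitch groups of elliptic curves defined over $\QQ$}, Experiment. Math. 10 (2001).
\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[JLK]{JLK} J. Johnson-Leung, G. Kings, \emph{On the equivariant main conjecture for imaginary quadratic fields}, J. reine angew. Math. 653 (2011).
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KS]{KS} P. Koymans, A. Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, arXiv:2405.09311.
\bibitem[Le]{Le} J. Lee, \emph{Universality of the cokernels of random $p$-adic Hermitian matrices}, arXiv:2205.09368.
\bibitem[MR]{MR} B. Mazur, K. Rubin, \emph{Organizing the arithmetic of elliptic curves}, Adv. Math. 198 (2005).
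\bibitem[Mi]{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, 2nd edition, 2006.
\bibitem[MS]{MS} A. Morgan, A. Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.
\bibitem[RVZ]{RVZ} F. Rodriguez-Villegas, D. Zagier, \emph{Which primes are sums of two cubes?}, CMS Conf. Proc. 15 (1995).
\bibitem[Ro]{Ro} E. Rosu, \emph{$L$-series values for sextic twists of elliptic curves over $\QQ[\sqrt{-3}]$}, arXiv:2006.13097.
\bibitem[Sm]{Sm} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.
\bibitem[Wo]{Wo} M. M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. 30 (2017).
\end{thebibliography}
\end{small}

\end{document}
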